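# Light spanners and small bonds give efficient approximation schemes for proper network design in $H$-minor-free graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The proper functions of Goemans and Williamson describe Steiner tree, Steiner forest, point-to-point connection and, when integer-valued, survivable network design. We show that every such problem with bounded requirements, in which edges may be bought repeatedly, has a randomized *efficient* polynomial-time approximation scheme in $H$-minor-free graphs. The best previous scheme for Steiner tree in these graphs takes time $n^{O(1/\epsilon)}$, and to our knowledge none had been published for Steiner forest. Exact dynamic programming on bounded treewidth is impossible for general proper functions, so we prove a stronger contraction theorem: contracting a small fraction of the weight of an $H$-minor-free graph leaves no large minimal cut. We also construct one light spanner that serves all proper functions on a given terminal set.

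## 1 Introduction

A network design problem asks for a cheap set of edges that crosses every cut often enough. We are given a connected graph $G$ with edge weights $w$, and oracle access to a function $f:2^{V(G)}\to\{0,\dots,R\}$. A *solution* is a vector $y\in\mathbb Z_{\ge0}^{E(G)}$ with $y(\partial U)\ge f(U)$ for every vertex set $U$. We seek one of minimum weight, denoted $\mathrm{OPT}(G,f)$. (Appendix A collects notation.) The function $f$ is *proper* if
$$f(\emptyset)=0,\qquad f(U)=f(V\setminus U),\qquad f(A\cup B)\le\max\{f(A),f(B)\}\ \text{ for disjoint }A,B.$$

For $R=1$, Goemans and Williamson [GW95] gave a 2-approximation. This case includes Steiner tree, Steiner forest, $T$-joins, exact tree partitioning, and point-to-point connection, where each component must hold equally many sources and sinks. Larger $R$ includes survivable network design, and Jain [Jai01] obtained the factor 2 for all $R$.

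Approximation schemes have been found one problem at a time. In planar graphs they are known for Steiner tree [BKM09], Steiner forest [BHM11, EKM12], and survivable network design with vertex requirements up to three [BK16, BZ17]. Borradaile, Demaine and Tazari [BDT14] carried several of the underlying spanners to bounded genus and conjectured that they extend to $H$-minor-free graphs. Light spanners are now known there for TSP [BLW17] and subset TSP [CFKL20]. Very recently, Le [Le26] used an embedding into treewidth $O(\log n/\epsilon)$ to obtain a randomized $n^{O(1/\epsilon)}$-time scheme for Steiner tree and several relatives. We study the following question.

**Question 1.** Does every proper network design problem with bounded requirements have an efficient approximation scheme in $H$-minor-free graphs?

Call an algorithm *efficient* if its running time is a function of its parameters times a polynomial in the input size whose degree depends only on $H$. The answer is yes.

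**Theorem 2.** *For every $H$, $R$ and $\epsilon>0$ there is an efficient randomized algorithm that, given an $H$-minor-free graph $G$ and a proper function $f\le R$, returns a solution of expected weight at most $(1+\epsilon)\mathrm{OPT}(G,f)$.*

Klein's framework [Kle08, DHK11] finds a light spanner, contracts it to bounded treewidth, and solves the result exactly. The last step fails for proper functions. Take $K_{2,t}$ with unit weights, and let $f=1$ on all nontrivial sets except possibly the two sides of one hidden cut between the two hubs. Deciding whether the optimum is $t$ or $t+1$ takes $2^t$ queries, although the treewidth is 2.

We therefore contract further. A *bond* is a minimal nonempty cut, and $\mathrm{bond}(G)$ is the largest number of edges in a bond of $G$. Sections 3 and 4 prove:

**Theorem 3.** *For every $H$ and $\eta>0$ there is a constant $b$ such that, in any connected weighted $H$-minor-free graph $G$, one can efficiently find an edge set $Z$ with $w(Z)\le\eta\,w(G)$ and $\mathrm{bond}(G/Z)\le b$.*

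**Theorem 4.** *For every $b$, $R$ and $\eta>0$ there is an efficient randomized algorithm that, given a connected graph with $\mathrm{bond}(G)\le b$ and a proper $f\le R$, returns a solution of expected weight at most $\mathrm{OPT}(G,f)+\eta\,w(G)$.*

Both errors are proportional to $w(G)$, so we also need a spanner. The planar constructions depend on an embedding, and the construction of [CFKL20] preserves only distances. In Section 5 we prove:

**Theorem 5.** *For every $H$, $R$ and $\epsilon>0$ there is a constant $L$ with the following property. Given a connected $H$-minor-free graph $G$ and a tree $T\subseteq G$, one can efficiently find a connected subgraph $G'\supseteq T$ with $w(G')\le L\,w(T)$ such that*
$$\mathrm{OPT}(G',f)\le(1+\epsilon)\mathrm{OPT}(G,f)$$
*for every proper $f\le R$ that satisfies $f(U)=f(U\cap V(T))$ for all $U$.*

Our constants are very large, and we do not optimize them. All error parameters lie in $(0,1)$, and $O(\cdot)$ hides dependence on the parameters.

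## 2 Analyzing proper functions

We use properness through the following standard facts. Lemmas 6–8 are proved in Appendix B.

**Lemma 6.** *Let $f$ be proper.*

(a) *If $A\subseteq B$, then each of $f(A)$, $f(B)$, $f(B\setminus A)$ is at most the maximum of the other two.*

(b) *A vector is a solution if it meets the requirement of every bond.*

(c) *Identifying vertices and taking maxima preserve properness. If $f(N)=0$, then $U\mapsto f(U\cap N)$ is proper.*

Contracting an edge set $Z$ does not increase the optimum. Conversely, a solution for $G/Z$ together with $R$ copies of $Z$ is a solution for $G$. In particular, we may assume that all weights are positive.

The prize-collecting clustering of Bateni, Hajiaghayi and Marx [BHM11] supplies the trees needed by Theorem 5.

**Lemma 7.** *In polynomial time one can find trees $T_j\subseteq G$ whose vertex sets partition $V(G)$, such that the functions $f_j(U)=f(U\cap V(T_j))$ are proper and*
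$$\sum_j w(T_j)\le\frac{10R}{\epsilon}\mathrm{OPT}(G,f),\qquad \sum_j\mathrm{OPT}(G,f_j)\le(1+\epsilon)\mathrm{OPT}(G,f).$$

Since $f\le\max_j f_j$, a sum of solutions for the $f_j$ is a solution for $f$.

### 2.1 Chains

Induction on bond size rests on the graph case of a lemma of Seymour (see [DOO95]).

**Lemma 8.** *If $B$ is a largest bond of a block $N$, then every bond of either component of $N-B$ has fewer than $|B|$ edges.*

Let $G$ be 2-connected and let $D$ be a nonempty set of edges.

- An *attachment* of a block of $G-D$ is a vertex of that block incident with an edge of $G$ outside it.
- A *bead* is a block with exactly two attachments, called its *poles*.
- A *chain* is a sequence of beads $N_1,\dots,N_m$ joined pole to pole, with two distinct *ends*. Its other vertices are *interior* and must be incident only with edges of the chain.
- A *section* of the chain in $N_i$ consists of the vertices of $N_1,\dots,N_{i-1}$ and a subset of $V(N_i)$ that contains the first pole of $N_i$ but not the second.

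When the edges of $G-D$ are partitioned into chains, a vertex interior to no chain is a *joint*.

**Lemma 9.** *Suppose every block of $G-D$ has bond size at most $b$.*

(a) *One can efficiently find $D'\supseteq D$ with $|D'|\le(1+2b)^b|D|$ such that the edges of $G-D'$ form at most $4|D'|$ chains, with at most $4|D'|$ joints.*

(b) *Given $\delta\in(0,1)$, one can also ensure that the heaviest beads, one from each chain, weigh at most $\delta\,w(G-D)$ in total. Then $|D'|$ is bounded in terms of $b$, $\delta$ and $|D|$. If $G-D$ has only one block, all resulting beads have bond size at most $b-1$.*

*Proof.* Consider the incidence forest of blocks and attachments. By 2-connectivity, each block has degree at least two in this forest. Every leaf is an end of an edge of $D$. Hence at most $2|D|$ nodes have degree three or more, and in particular at most $2|D|$ blocks are not beads.

To *open* a block, move one of its largest bonds into $D$. This can be done efficiently, because graphs with bounded bond size exclude a grid minor and so have bounded treewidth [Bod96, ALS91]. Open all blocks that are not beads, and repeat. Each round multiplies $|D|$ by at most $1+2b$. New non-beads arise only inside blocks just opened, so by Lemma 8 there are at most $b$ rounds.

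Now cut the forest at the attachments that meet $D'$ or have degree at least three. The resulting paths are the chains of (a).

For (b), as long as the heaviest beads weigh too much, open them and apply (a) again. Each edge lies in at most $b$ opened blocks, so this happens at most $b/\delta$ times. A sole initial block must be opened because $\delta<1$. ∎

## 3 An $H$-minor-free graph contracts cheaply to a graph with small bonds

We first contract to bounded treewidth. There we find a light cycle basis whose cycles overlap in a tree-like pattern. Contracting a few of these cycles makes the pattern shallow, and this forces all bonds to be small.

### 3.1 Tools: contraction and treedepth

**Contraction decomposition** [DHK11]. For every $k$, the edges of an $H$-minor-free graph can be partitioned in polynomial time into $k+1$ sets such that contracting any one of them gives treewidth $O_H(k)$.

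**Treedepth fragility** [DS20]. For all $t$ and $q$ there is a constant $d$ such that every vertex-weighted graph of treewidth at most $t$ has a vertex set, carrying at most a $1/q$ fraction of the weight, whose deletion leaves treedepth at most $d$.

Having treedepth at most $d$ is expressible in monadic second-order logic, so the lightest such set can be found efficiently [Bod96, ALS91].

Let $W=w(G)$. We contract weight at most $\eta W/2$ by the first result and discard loops, so we may assume that $G$ has bounded treewidth. There is then a rooted binary tree whose leaves are the edges of $G$ with the following property. For each node $x$, the set $E_x$ of edges below $x$ shares at most $\omega=O(1)$ *boundary* vertices with the remaining edges.

### 3.2 Building a light cycle basis

We construct a forest $F_x\subseteq E_x$ for every node, working upward. At a leaf, $F_x=E_x$.

Given $F_x$, take the union of its paths between boundary vertices. Cut this union at boundary vertices and at vertices where it branches. The result is at most $2\omega$ paths, which we call the *threads* of $x$. They have the following property:

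> $(\ast)$ A cycle whose intersection with $E_x$ lies in $F_x$ meets $E_x$ in a union of threads of $x$.

Indeed, that intersection consists of paths in $F_x$ between boundary vertices.

At an internal node $x$, begin with the union of the children's forests. While it contains a cycle $C$, *record* $C$ at $x$. By $(\ast)$, $C$ consists of at most $4\omega$ threads of the children. Charge $C$ to its heaviest thread and delete one edge of that thread. What remains at the end is $F_x$. The two forests share at most $\omega$ vertices, so at most $\omega$ cycles are recorded at $x$.

**Claim 10.** *The recorded cycles form a basis of the cycle space and have total weight at most $4\omega W$.*

*Proof.* Each recorded cycle has an edge that lies in no later one, and the undeleted edges form a spanning tree. So the cycles are a basis. By $(\ast)$, a later cycle that used an edge of a charged thread would use the entire thread, including its deleted edge. Thus the charged threads are edge-disjoint. ∎

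Rizzi [Riz09] builds light cycle bases in general graphs by a related greedy removal. Geniet and Giocanti [GG26] show that minor-free graphs have bases that use each edge boundedly often. We need control over the pattern of overlaps as well.

Set $q=\lceil16\omega/\eta\rceil$. Let $Z_1$ consist of the edges in more than $q$ recorded cycles, so that $w(Z_1)\le\eta W/4$. Let $\Gamma$ be the graph on the recorded cycles in which two cycles are adjacent if they share an edge outside $Z_1$.

**Claim 11.** *The treewidth of $\Gamma$ is at most $\omega+2\omega q$.*

*Proof.* Put into the bag of $x$ the cycles recorded at $x$, together with the cycles recorded at proper ancestors of $x$ that use an edge of $E_x\setminus Z_1$. The bags containing a given cycle form a subtree, and adjacent cycles meet in the bag of a leaf. By $(\ast)$, a cycle of the second kind contains a thread of $x$ that has an edge outside $Z_1$. Such a thread lies in at most $q$ cycles. ∎

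### 3.3 Bounding the bonds

Give each vertex of $\Gamma$ the weight of its cycle. By treedepth fragility there is a set $Y$ of cycles, of weight at most $\eta W/4$, such that $\Gamma-Y$ has treedepth $d=O(1)$. Let $Z$ consist of $Z_1$ and all edges of cycles in $Y$. Together with the first contraction, this has weight at most $\eta W$.

Consider the incidence matrix over $\mathbb F_2$ whose rows are the recorded cycles outside $Y$ and whose columns are the edges outside $Z$. An edge set is a cut exactly when it meets each basis cycle evenly. Hence the bonds of $G/Z$ are the *circuits* of this matrix, meaning its minimal nonempty sets of columns with sum zero.

We show by induction on $d$ that circuits have size at most $2^d$. With no rows, they have size one. By minimality, a circuit touches rows of at most one component of $\Gamma-Y$, so we may assume this graph is connected. Remove a row whose removal lowers the treedepth. A circuit $B$ is a disjoint union of circuits of the smaller matrix. Either one of them is even in the removed row, or two of them are odd in it. By minimality, $B$ is that one circuit or the union of those two. Thus $|B|\le 2\cdot2^{d-1}$, which proves Theorem 3. ∎

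## 4 Graphs with small bonds are easy for every proper function

**Overview: making the beads independent.** Lemma 9 leaves boundedly many edges, whose multiplicities we can enumerate, and boundedly many chains. A requirement may still couple beads in different chains. We show that the coupling disappears once a narrowest section of each chain is known. We then find such a section by sampling: either narrow sections are plentiful, or it is cheap to widen them all.

Given multiplicities $y$, the *capacity* of a section is the number of copies of chain edges leaving it. The *connectivity* of a bead or chain is the least number of its edge copies that separate its poles or ends within it.

### 4.1 Separating the beads

Suppose $G$ consists of $D'$ and chains, and each chain $C$ has a distinguished bead that is a single edge, called its *pivot*. Obtain $G_0$ by contracting every non-pivot bead to a vertex. For a non-pivot bead $\beta$, obtain $G_\beta$ in the same way but leave $\beta$ uncontracted.

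**Lemma 12.** *Let $y$ give multiplicity $\lambda_C$ to the pivot of each chain $C$, and connectivity at least $\lambda_C$ to every bead of $C$. If $y$ meets the requirements in $G_0$ and in every $G_\beta$, then $y$ is a solution in $G$.*

*Proof.* By Lemma 6(b), it suffices to consider $U$ such that both $U$ and its complement are connected.

*One side, say $U$, contains no joint.* Then $U$ lies in the interior of one chain $C$. If it contains no pole, it defines a cut of some $G_\beta$. Otherwise $U=X'\setminus X$ for sections $X\subset X'$ in different beads. Their capacities satisfy $c,c'\ge\lambda_C$.

Let $X^*$ be the section in the pivot. The set $X\triangle X^*$ is either empty or defines a cut of some $G_\beta$ with $c+\lambda_C$ edges. The analogous statement holds for $X'$. The three sections are nested, so Lemma 6(a) gives
$$f(U)\le\max\{f(X\triangle X^*),f(X'\triangle X^*)\}\le\max\{c,c'\}+\lambda_C\le c+c'=y(\partial U).$$

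*Both sides contain joints.* A chain with both ends on one side lies entirely on that side. Every other chain is split at a section. Obtain $U^*$ by moving all these splits to the pivots, and obtain $U_C$ from $U^*$ by moving the split of $C$ back. These sets define cuts of $G_0$ or of some $G_\beta$, with at most $y(\partial U)$ edges each. Thus $f(U^*)$ and all $f(U_C)$ are at most $y(\partial U)$.

The sets $U^*$ and $U_C$ are nested, so $f(U^*\triangle U_C)\le y(\partial U)$ as well. We get $U$ from $U^*$ by adding or removing these disjoint differences one at a time. Lemma 6(a) gives $f(U)\le y(\partial U)$. ∎

### 4.2 Sampling a narrow section

The *$\delta$-level* of a chain $C$ under $y$ is the largest $\lambda\le R$ such that adding edge copies of weight at most $\delta\,w(C)$ gives $C$ connectivity at least $\lambda$.

**Lemma 13.** *Given a chain whose beads have bond size at most $b$, one can efficiently sample a section, without knowing $y$, with the following guarantee. If the $\delta$-level under $y$ is $\lambda<R$, then the section has capacity at most $\lambda$ with probability at least $p(b,R,\delta)>0$.*

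*Proof.* We use induction on $b$. Choose a bead $N$ with probability proportional to its weight. Add an auxiliary edge between its poles, and apply Lemma 9(b) with parameter $1/2$, taking this edge as $D$. The resulting subchains have beads of bond size at most $b-1$. For $b=1$ there are no subchains.

Sample a section in each subchain independently. Assign the joints to two sides uniformly at random, subject to separating the poles of $N$. Split each subchain whose ends are separated at its sampled section, and put every other subchain on the side of its ends. This determines a section of $C$ in $N$.

Call a bead $N$ *expensive* if raising its connectivity to $\lambda+1$ costs more than $\delta w(N)/2$. Over all beads these costs add up to more than $\delta w(C)$, and each is at most $R\,w(N)$. So the chosen bead is expensive with probability at least $\delta/(2R)$.

Suppose it is, and let $\lambda_i$ be the $(\delta/2)$-level of its $i$th subchain. Raising every subchain to its level costs at most $\delta w(N)/2$. Afterward, therefore, some cut with at most $\lambda$ edges still separates the poles. In this cut, the multiplicities of the cut edges outside the subchains, plus the $\lambda_i$ of the subchains with separated ends, add up to at most $\lambda<R$.

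With constant probability we assign the joints as this cut does and, by induction, sample a section of capacity at most $\lambda_i$ in each of these subchains. ∎

### 4.3 The recursion

**Lemma 14.** *Let $G$ be 2-connected and consist of a block $N$ with $\mathrm{bond}(N)\le b$ and a nonempty set $D$ of $O(1)$ edges with prescribed multiplicities. Let $f\le R$ be proper, and count only the weight bought in $N$. One can efficiently decide whether a solution exists and, if so, find one of expected weight at most $\mathrm{OPT}+\eta\,w(N)$.*

*Proof.* A solution exists exactly when $R$ copies of $N$ give one. To test this we need only check the $O(1)$ cuts that do not split $N$. We keep this solution as a fallback and use induction on $b$.

Put $\delta=\eta/(R+3)$ and apply Lemma 9(b). The beads have bond size at most $b-1$, and there are none if $b=1$. Repeat the following steps a constant number of times, and return the best solution found.

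1. In each chain $C$, sample a section $X_C$ by Lemma 13. Let $N_C$ be the bead in which it lies.
2. Replace $N_C$ by a pivot edge. Identify the vertices of $N_C$ in $X_C$ with the first pole and the others with the second.
3. Try all multiplicities in $\{0,\dots,R\}$ for the edges of $D'\setminus D$ and for the pivots. Write $\lambda_C$ for the multiplicity of the pivot of $C$. Discard choices that violate a requirement in $G_0$.
4. For each non-pivot bead $\beta$ of each chain $C$, let $c$ be the minimum cut between the poles of $\beta$ in $G_\beta-E(\beta)$. Solve $G_\beta$ recursively with error $\delta$, after raising the requirement of every set that separates these poles to at least $\lambda_C+c$. Discard the choice if this instance is infeasible.
5. Combine the results and buy $R$ copies of every $N_C$.

**Validity.** Each $G_\beta$ is 2-connected and has $O(1)$ prescribed edges. One pole of $\beta$ meets no prescribed edge other than the pivot, so $c\le\lambda_C$. The new requirement function is therefore at most $2R$, and it is proper by Lemma 6(c). Its added requirement says exactly that $\beta$ has connectivity at least $\lambda_C$.

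Lemma 12 now shows that we have a solution in the graph with pivots. A cut of $G$ that splits some $N_C$ has at least $R$ edges, and every other cut is also a cut of the graph with pivots. So every output is a solution.

**Weight.** Fix an optimal $y$ with entries at most $R$ on $N$, and let $\lambda_C$ be the $\delta$-level of $C$. Let $y^+$ be obtained by raising each chain to its level, at total extra cost at most $\delta w(N)$.

With enough repetitions, except with probability $\delta/R$, some repetition samples an $X_C$ of capacity at most $\lambda_C$ under $y$ for every chain with $\lambda_C<R$. In that repetition, consider the choice that uses these $\lambda_C$ and agrees with $y$ on $D'$.

A cut of $G_0$ or $G_\beta$ either contains a pivot of multiplicity $R$, or has at least as many edges as $y$ has in the corresponding cut of $G$. So the choice passes Step 3, and the restriction of $y^+$ to $\beta$ solves the recursive instance. Beyond $w(y)$, we pay at most $\delta w(N)$ for $y^+$, at most $R\delta w(N)$ for the beads $N_C$, and at most $\delta w(N)$ in expectation for the recursion. The fallback adds at most $\delta w(N)$ in expectation.

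**Time.** There are $O(1)$ recursive calls per bead, the beads are edge-disjoint, and the depth is at most $b$. ∎

*Proof of Theorem 4.* Every bond lies in one block, so by Lemma 6(b) the blocks can be solved independently. For each block, contract all the others, add an edge of prescribed multiplicity zero parallel to one of its edges, and apply Lemma 14. ∎

## 5 One light spanner serves every proper function

Let $K=V(T)$. We first cut a solution into pieces of bounded size that meet only in $K$. We then find a light set of Steiner vertices to which every such piece can be moved. Finally, we preserve the distances among these vertices and $K$.

### 5.1 Definitions and tools

We view the edges of $G$ as continuous segments and write $d$ for distance. A *network* is a multigraph whose nodes include $K$ and are placed at points of $G$, with each node of $K$ placed at itself. The length of an edge is the distance between its ends. The network is *feasible* if at least $f(U\cap K)$ edges leave each node set $U$.

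Feasibility does not depend on where the nodes outside $K$ are placed. Placing them at vertices and replacing edges by paths gives a solution.

We use four results on $H$-minor-free graphs.

**Divisions** [AST90, Fre87]. Any $m$ edges can be partitioned into groups of at most $s$ edges so that the number of pairs consisting of a group and a vertex it shares with another group is $O_H(m/\sqrt s)$.

**Shortcut partitions** [CCL+24]. For every $\Delta>0$ one can partition the vertices, in polynomial time, into connected clusters of diameter at most $\Delta$ with the following property. The clusters of any $u$ and $v$ are joined in the cluster graph by a path of $O_H(\lceil d(u,v)/\Delta\rceil)$ edges, all of whose clusters meet one shortest $u$–$v$ path.

**Low-treedepth colorings** [NO08]. For every $p$ one can efficiently color the vertices with $O_{H,p}(1)$ colors so that any $p$ color classes induce treedepth at most $p$.

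**Subset spanners** [CFKL20]. For any vertex set one can efficiently find a subgraph that preserves its distances within a factor $1+\epsilon$ and weighs $O_{H,\epsilon}(1)$ times its minimum Steiner tree.

### 5.2 Cutting a solution into pieces

The next lemma plays the role that the theorem of Borchers and Du [BD97] plays for Steiner trees.

**Lemma 15.** *For some $k=O(1)$, there is a feasible network of length at most $(1+5\epsilon)\mathrm{OPT}(G,f)$ that is a union of connected* pieces*, each with at most $k$ edges, sharing only nodes of $K$.*

*Proof.* Let $y\le R$ be optimal. To *anchor* a node, distribute its edges among copies of it, and join each copy by $R$ parallel edges to the same nearest vertex of $K$. This preserves feasibility, since a cut with fewer than $R$ edges keeps all copies together.

**Separating scales.** Let $\rho(x)=d(x,K)$ and $\Lambda=e^{R/\epsilon}$. Choose $\theta$ uniformly in $[0,1]$, and set
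$$r_j=\tfrac12 w_{\min}\Lambda^{j-1-\theta}\qquad(j\ge0),$$
where $w_{\min}$ is the least edge weight. Subdivide the support of $y$ wherever $\rho$ equals some $r_j$, and let $A$ be the sum of $\rho$ over these points.

Along an edge, $\rho$ has slope $\pm1$. The values $r_j$ have density at most $1/(s\ln\Lambda)$ at $s$. Hence $\mathbb E A\le w(y)/\ln\Lambda$. Fix $\theta$ so that $A\le\epsilon w(y)/R$ and no subdivision point is a vertex or a local maximum of $\rho$.

Anchor each subdivision point, with one copy for each side. This costs at most $2\epsilon w(y)$. The parts with $\rho\le r_0$ are single segments at $K$, and with their anchors they are pieces already. Apart from anchors, every other component $J$ lies in a band $r\le\rho\le\Lambda r$. It meets the rest of the network only in its $p$ anchored leaves, and we delete it if $p\le1$. Summed over all components, $\sum pr\le2A\le2w(y)$.

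**Removing branch points.** Apply Theorem 3 to $J$ with $\eta=\epsilon/R$, and replace $Z$ by $R$ copies of a spanning forest of $Z$. Over all components this costs at most $\epsilon w(y)$.

If the anchored leaves all map to one vertex of $J/Z$, keep only the tree that contains them. Otherwise add an auxiliary cycle $D$ through their images, keep only the block containing $D$, and apply Lemma 9(a). This gives $O(p)$ edges and $O(p)$ chains. Replace each chain of connectivity $\lambda$ by $\min\{\lambda,R\}$ copies of its shortest end-to-end path. By Menger's theorem, this does not increase the length.

Feasibility is preserved. A cut with fewer than $R$ edges splits no tree of the forest. It can therefore be extended over the old chains and the discarded blocks without gaining edges.

Remove $D$, undo the contraction, and prune leaves and components that have no anchor. The support has $O(p)$ independent cycles and at most $p$ leaves. Suppress its vertices of degree two, keeping the least multiplicity on each path. The result is a minor-free graph with $O(p)$ edges.

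**Dividing.** Divide these edges into groups of size at most $s$. Anchor each shared node, with one copy for each of its groups. This costs $R\Lambda r\cdot O(p/\sqrt s)$, which is at most $\epsilon pr$ for a large enough constant $s$. The total is at most $2\epsilon w(y)$. Each group, with its anchors, has at most $k=3Rs$ edge copies. ∎

### 5.3 Few terminals need Steiner vertices

Put $\delta=\epsilon/k$. A *scale* is a power of two between $w_{\min}$ and $2k\,w(G)$. There are polynomially many scales.

A vertex $x\in K$ is *flat at scale $r$* if some $z\in K$ satisfies
$$|d(z,u)-d(z,v)|\ge d(u,v)-\delta r$$
for all $u,v\in K$ within distance $r$ of $x$. Let $X_r$ be a maximal set of non-flat vertices with pairwise distances at least $\delta r$.

The following bound is in the spirit of Jones's traveling salesman theorem [Jon90] and the multiscale charging of [BLW17]. It does not use minor-freeness.

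**Lemma 16.** $\sum_r r|X_r|=O(w(T))$.

*Proof.* Let $\Phi(a)$ be the infimum weight of a connected subgraph of a subdivision of $G$ that comes within distance $a$ of every vertex of $K$. Then $\Phi$ is nonincreasing and at most $w(T)$. With $a=\delta r/20$, we prove
$$r|X_r|=O\big(\Phi(a)-\Phi(21r)\big).$$
The intervals $[a,21r]$ have bounded overlap, so summing over $r$ proves the lemma.

Take any tree $F_0$ that comes within $a$ of every vertex of $K$, and put $S=w(F_0)-\Phi(21r)$. It suffices to show $r|X_r|=O(S)$.

Root $F_0$. Let $F$ consist of the root and all points that have a descendant at tree distance at least $a$. Each $x\in K$ has a point $x'\in F$ within distance $2a$. If $F$ has $\ell$ non-root leaves, then $a\ell\le w(F_0)-w(F)\le S$. If $\ell=0$, every vertex is flat, so assume $\ell\ge1$.

For $x\in X_r$, let $I_x$ be the set of points of $F$ within tree distance $10r$ of $x'$. Give $x$ the first of the following types that applies.

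1. The point $x'$ is within tree distance $20r$ of the root, a leaf, or a branch point.
2. The path $I_x$ has points $u,v$ with $d_F(u,v)>d(u,v)+a$.
3. Some point of $F\setminus I_x$, called the *target* of $x$, is within distance $2r$ of $x'$.

Some type applies. Otherwise every $u\in K$ within $r$ of $x$ has $u'\in I_x$. Choose $z$ among these vertices so that $z'$ comes first along $I_x$. Then
$$|d(z,u)-d(z,v)|\ge d_F(u',v')-9a\ge d(u,v)-13a,$$
so $x$ would be flat.

The points $x'$ for $x\in X_r$ are at least $16a$ apart. Since $F$ consists of at most $2\ell$ unbranched paths, there are $O(\ell)=O(S/r)$ vertices of type 1. For each of the other two types, keep a constant fraction of its vertices whose paths $I_x$ are disjoint.

For type 2, replace each offending subpath by a shortest path. Each replacement saves at least $a$, and the result is connected and within $21r$ of every vertex of $K$. So there are $O(S/r)$ vertices of type 2.

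For type 3, draw an arc from $x$ to $u$ if the target of $x$ lies in $I_u$. Out-degrees are at most one, so we can keep at least a third of the vertices, say $m$ of them, with no arcs among them. Delete from $F$ the two open segments of length $4r$ next to each kept $x'$. This leaves $m$ isolated points and $m+1$ other components.

Join each isolated point to its target by a shortest path. Then restore at most $m$ of the deleted segments to reconnect the graph. We save at least $4rm-2rm$ and remain within $21r$ of every vertex of $K$. Thus $m\le S/(2r)$. ∎

### 5.4 Choosing the Steiner vertices

The next lemma is a weighted analogue of the Steiner-tree-preserving closures used in kernelization [EKM+19].

**Lemma 17.** *For each scale $r$ one can efficiently find a set $P_r$ of $O(|X_r|)$ vertices within distance $13r$ of $K$ with the following property. Take a connected piece with at most $k$ edges and length at most $r$, whose nodes lie at vertices and include a node of $K$. Its nodes outside $K$ can be moved into $K\cup P_r$ while increasing its length by at most $12\epsilon r$.*

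*Proof.* **Flat pieces.** Suppose some node of the piece in $K$ is flat, with witness $z$. Label each node $v$ by $d(z,v)$. The sum over edges of the absolute label differences is at most the length of the piece.

Minimize this sum over the labels of nodes outside $K$. It is piecewise linear, and has a minimum in which each such label equals the label of one of the piece's nodes in $K$. Move the nodes accordingly. By flatness, the length grows by at most $k\delta r=\epsilon r$.

**Constructing $P_r$.** If $X_r$ is empty, take $P_r=\emptyset$. Otherwise take a shortcut partition with $\Delta=\delta r$, and choose a center in each cluster. Take a low-treedepth coloring of the cluster graph, for a constant $p$ specified below.

For each set of $p$ colors, take a depth-first search forest of the induced subgraph and add a common virtual root. The depth is at most $2^p$. Moreover, every path in that subgraph contains a cluster that is an ancestor of all its other clusters.

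For each cluster, list the distances from its center to the centers of its ancestors. Round them up to multiples of $\Delta$, and record distances greater than $7r$ as $\infty$. The *type* of a cluster consists of this list and the set of types of its children. There are $O(1)$ types.

Mark the clusters that meet $X_r$, along with their ancestors. Then, working downward, mark one child of each occurring type below every marked node. This marks $O(|X_r|)$ clusters. Let $P_r$ contain, over all color sets, the marked centers within distance $13r$ of $K$.

Each forest has a map $\varphi$ into its marked nodes that preserves types and parenthood and fixes the initially marked nodes. To define it, work downward and send every other node to a marked child of the same type below the image of its parent.

**Other pieces.** Suppose no node of the piece in $K$ is flat. Temporarily move each such node to a vertex of $X_r$ within distance $\Delta$. Each edge grows by at most $2\Delta$ and now has length at most $3r$. The shortcut paths for all edges use $O(1)$ clusters in total. Choose $p$ to be at least this bound, so that one of our forests contains them all.

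For an edge $uv$, consider the highest cluster on its shortcut path. This cluster meets a shortest $u$–$v$ path. So the distances from its center to the centers of the clusters of $u$ and $v$ add up to at most $d(u,v)+4\Delta\le7r$. Applying $\varphi$ increases this sum by at most $2\Delta$.

Move each node outside $K$ to the center of the image of its cluster. Return each node of $K$ to its own position, which is within $2\Delta$ of the center of its fixed cluster. Every edge has grown by at most $12\Delta$ in total, so the piece has grown by at most $12\epsilon r$. Its length is now at most $13r$, so all the centers used belong to $P_r$. ∎

**Total weight of the spanner.** Let $P=\bigcup_rP_r$. By Lemma 16, the set $K\cup P$ has a Steiner tree of weight at most
$$w(T)+\sum_r13r|P_r|=O(w(T)).$$
Let $G'$ be the union of $T$ and a connected subset spanner for $K\cup P$. Then $w(G')=O(w(T))$, and the construction does not depend on $f$.

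Now take the pieces of Lemma 15. A piece with at most one node in $K$ can be collapsed to a single vertex of $K$.

In every other piece, first move all nodes to vertices of $G$. To do this, slide the nodes at one interior point of an edge together until they reach another node or a vertex. The length is concave along this motion, so one of the two directions does not increase it.

The length $\ell$ of the piece now lies in $(r/2,r]$ for some scale $r$. Lemma 17 moves the piece into $K\cup P$ with length at most $(1+24\epsilon)\ell$. Routing its edges in $G'$ loses another factor $1+\epsilon$. Rescaling $\epsilon$ proves Theorem 5. ∎

### 5.5 Assembling the approximation scheme

*Proof of Theorem 2.* Apply Lemma 7, and construct the spanner $G_j$ of Theorem 5 for each tree $T_j$. Put $\eta=\epsilon^2/(R^2L)$. In each $G_j$, find the set $Z_j$ of Theorem 3, solve $(G_j/Z_j,f_j)$ by Theorem 4, and add $R$ copies of $Z_j$.

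The sum of the results is a solution for $f$. Its expected weight is at most
$$(1+\epsilon)\sum_j\mathrm{OPT}(G,f_j)+(R+1)\eta L\sum_jw(T_j)\le\big((1+\epsilon)^2+20\epsilon\big)\mathrm{OPT}(G,f).$$
Rescaling $\epsilon$ completes the proof. ∎

### 5.6 Toward unbounded requirements

We undo every contraction by buying $R$ copies of the contracted edges. This step, like anchoring, needs both a bound on $R$ and permission to repeat edges. Our proof therefore covers neither requirements that grow freely with the input nor the version with $R\ge2$ in which each edge is available only once. For $R=1$, repeated edges are never useful and Theorem 2 has no such restriction.

Randomness enters only through Lemma 13. Enumerating its outcomes gives a deterministic polynomial-time scheme, but we do not know whether that scheme can be made efficient.

## A Notation

Graphs may have parallel edges. We write $\partial U$ for the set of edges with exactly one end in $U$, and put $y(F)=\sum_{e\in F}y_e$ and $w(y)=\sum_e w(e)y_e$. The graph $G/Z$ is obtained by contracting $Z$ and deleting loops. We may take $H$ to be a clique on at least four vertices, so that subdividing edges preserves $H$-minor-freeness.

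A *block* is a maximal connected subgraph with at least one edge and no cut vertex of its own. A graph is *2-connected* if it is a block with at least two edges.

In a connected graph, $\partial U$ is a bond exactly when both sides are nonempty and connected. A bond of a connected subgraph extends to a bond of the whole graph, so passing to a connected subgraph does not increase bond size.

The *treedepth* of the empty graph is zero. For a disconnected graph it is the maximum over the components. For a connected graph it is one plus the minimum treedepth obtained by deleting a vertex.

## B Omitted proofs

*Proof of Lemma 6.* (a) The sets $A$, $B\setminus A$ and $V\setminus B$ partition $V$. Each is the complement of the union of the other two.

(b) If the requirement of $U$ is violated, then so is that of some component $U'$ of $G[U]$. By symmetry, so is that of some component of $G-U'$. The complement of this component is connected.

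(c) Only the symmetry of $U\mapsto f(U\cap N)$ needs an argument. Since $f(N)=0$, part (a) gives $f(U\cap N)=f(N\setminus U)$. ∎

*Proof of Lemma 7.* We use the following form of prize-collecting clustering [BHM11]. Given a weighted graph with vertex potentials $\phi\ge0$, one can find in polynomial time a subgraph $M$ of weight at most $2\sum_v\phi(v)$ with this property: for every subgraph $F$ there is a vertex set $Q$ with $\phi(Q)\le w(F)$ such that vertices outside $Q$ that are connected in $F$ are also connected in $M$.

Run the algorithm of [GW95] on the proper function $\min\{f,1\}$. It gives a spanning forest $S$ of weight at most $2\,\mathrm{OPT}$, each of whose components has requirement zero. Contract each component $S_i$ and give it potential $2R\,w(S_i)/\epsilon$. Let the $T_j$ be spanning trees of the components of $S\cup M$. Their total weight is at most $(2+8R/\epsilon)\mathrm{OPT}$. Their vertex sets have requirement zero, so each $f_j$ is proper.

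Let $y$ be optimal, and take the set $Q$ for its support in $G/S$. Consider a component $C$ of $S\cup\mathrm{supp}(y)$. Let $C'$ be the union of the components of $S$ in $C$ that are not in $Q$. Then $C'$ lies in a single $T_j$.

We claim that $y|_C$, together with $R$ copies of each $S_i\in Q$ inside $C$, is a solution for $U\mapsto f(U\cap C')$. A cut that splits such an $S_i$ has at least $R$ edges. For any other cut, Lemma 6(a) gives
$$f(U\cap C')=f(U\cap C)\le y(\partial(U\cap C))=y|_C(\partial U).$$

For $S_i\in Q$, another $R$ copies of $S_i$ solve $U\mapsto f(U\cap V(S_i))$. Each $V(T_j)$ is a disjoint union of sets of these two kinds. Therefore
$$\sum_j\mathrm{OPT}(G,f_j)\le w(y)+2R\sum_{S_i\in Q}w(S_i)=w(y)+\epsilon\,\phi(Q)\le(1+\epsilon)w(y).\qquad∎$$

*Proof of Lemma 8.* Let $B=\partial A$, with other side $\bar A$. Suppose $N[A]$ has a bond $B'$ with sides $A_1,A_2$ and $|B'|\ge|B|$. If both sides have a neighbor in $\bar A$, then $\partial A_1$ is a bond of $N$ larger than $B$. So assume that $A_2$ has no neighbor in $\bar A$.

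Since $N$ has no cut vertex, there are two paths from $\bar A$ to $A_2$ whose interiors are disjoint, nonempty and contained in $A_1$. Extend these interiors to a partition of $A_1$ into two connected sets. Each of the two is adjacent to both $\bar A$ and $A_2$.

Attach each of $\bar A$ and $A_2$ to the set to which it sends fewer edges, breaking ties arbitrarily. Both resulting sides are connected. The bond between them has at least $|B|/2+|B'|/2+1>|B|$ edges, a contradiction. ∎
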